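\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\usepackage[a4paper,lmargin=3cm,rmargin=3cm,tmargin=4cm,bmargin=4cm]{geometry}

\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\abs}[1]{\left|{#1}\right|}
\newcommand{\set}[1]{\left\{{#1}\right\}}
\newcommand{\norm}[1]{\left\|{#1}\right\|}
\newcommand{\duality}[1]{\langle{#1}\rangle}
\newcommand{\lipfree}[1]{\mathcal{F}({#1})}
\newcommand{\lipnorm}[1]{\|{#1}\|_L}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\bwt}[1]{\beta\wt{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\mx}[1]{|{#1}|_*}
\newcommand{\dbm}{d_{\mathrm{BM}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
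\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{An Amir--Cambern theorem for Lipschitz-free spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is an absolute constant $\varepsilon_0>0$ such that two real Banach spaces $X$ and $Y$ are Lipschitz isomorphic whenever the Banach--Mazur distance between $\mathcal{F}(X)$ and $\mathcal{F}(Y)$ is less than $1+\varepsilon_0$. In that range, this distance and the Lipschitz distance between $X$ and $Y$ exceed $1$ by comparable amounts. More generally, if $\dim X\geq 2$ and $N$ is any complete metric space, then a normalised isomorphism from $\mathcal{F}(X)$ onto $\mathcal{F}(N)$ of small distortion $1+\varepsilon$ acts on molecules, up to a sign and an error $O(\varepsilon)$, through a quasisymmetric homeomorphism of $X$ onto $N$. The proof is based on de Leeuw representations and makes no use of extreme points.
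\end{abstract}

\subjclass[2020]{Primary 46B04, 46B80; Secondary 46B20, 46E15, 30L10.}
\keywords{Lipschitz-free space, de Leeuw representation, Amir--Cambern theorem, Banach--Mazur distance, Lipschitz isomorphism}

\maketitle

\section{Introduction}

Let $(M,d)$ be a complete metric space with a distinguished point $0$. The real-valued Lipschitz functions on $M$ that vanish at $0$ form a Banach space $\Lip_0(M)$, in which the norm $\lipnorm{f}$ is the least Lipschitz constant of $f$. The evaluation functionals $\delta(x)$, $x\in M$, generate a predual $\lipfree{M}$ of this space, called the \emph{Lipschitz-free space} over $M$. Its unit ball is the closed convex hull of the \emph{molecules}
$$
m_{xy}=\frac{\delta(x)-\delta(y)}{d(x,y)},\qquad x\neq y\in M .
$$
The basic theory can be found in \cite{GK,Weaver}.

A Lipschitz map that preserves base points extends to an operator between the free spaces whose norm is its Lipschitz constant. Write $\dbm$ for the Banach--Mazur distance, and $d_L(X,Y)$ for the \emph{Lipschitz distance}, the infimum of $\Lip(u)\Lip(u^{-1})$ over all bijections $u:X\to Y$. Then
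\begin{equation}
\label{eq:trivial}
\dbm(\lipfree{X},\lipfree{Y})\leq d_L(X,Y)
\end{equation}
for any Banach spaces $X$ and $Y$. This underlies the use of free spaces in non-linear geometry initiated by Godefroy and Kalton \cite{GK}, and it raises the question of how much of $X$ can be read back from $\lipfree{X}$. The isomorphism class of $\lipfree{X}$ forgets a great deal. Dutrieux and Ferenczi \cite{DF} proved that $\lipfree{c_0}$ and $\lipfree{C[0,1]}$ are isomorphic, although $c_0$ and $C[0,1]$ are not Lipschitz isomorphic. The situation is familiar from spaces of continuous functions, where the isomorphism class of $C(K)$ does not determine $K$. In that setting Amir \cite{Amir} and Cambern \cite{Cambern} showed that an isomorphism of distortion less than $2$ does determine it.

For free spaces, the results of this kind that we know of concern exact isometries. Mayer-Wolf \cite{MW} and Weaver \cite[Section 3.8]{Weaver} treated spaces with strong concavity properties. Finite spaces were settled in \cite{AFGZ}, and C\'uth, Doucha and Titkos \cite{CDT} dealt with spaces that have sufficiently many preserved extreme molecules. Aliaga, Perneck\'a and Smith developed the theory of de Leeuw representations in \cite{APS1}, went on to prove in \cite{APS2} that all extreme points of $B_{\lipfree{M}}$ are molecules, and deduced a Banach--Stone theorem for concave spaces. All these descriptions recognise molecules by their extremality. This is not possible when $M$ is a Banach space, because then $B_{\lipfree{M}}$ has no extreme points. In \cite{CDT}, even the isometries of $\lipfree{\RR^n}$ are left for future work.

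The purpose of this paper is to prove an Amir--Cambern theorem for free spaces over Banach spaces. We show that there are absolute constants $\ep_0,C>0$ such that \eqref{eq:trivial} can be reversed in the form
$$
d_L(X,Y)-1\leq C\,\big(\dbm(\lipfree{X},\lipfree{Y})-1\big)\qquad\text{whenever}\qquad \dbm(\lipfree{X},\lipfree{Y})<1+\ep_0
$$
(Theorem \ref{th:main}). No assumption is made on the dimension, density or geometry of $X$ and $Y$. Some threshold is necessary by \cite{DF}, and the linear rate cannot be improved, by \eqref{eq:trivial}. The conclusion also cannot be strengthened to linear isomorphism, since Tanaka \cite{Tanaka} has recently constructed non-isomorphic separable Banach spaces at Lipschitz distance $1$.

The theorem follows from a description of the isomorphisms themselves (Theorem \ref{th:molecules}). Suppose that $\dim X\geq 2$, that $N$ is any complete metric space, and that $T:\lipfree{X}\to\lipfree{N}$ is a normalised isomorphism of small distortion $1+\ep$. Then there is a quasisymmetric homeomorphism $\varphi:X\to N$ such that, up to a global sign,
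$$
\norm{Tm_{xy}-m_{\varphi(x)\varphi(y)}}\leq C\ep\qquad\text{for all }x\neq y\in X .
$$

In place of extremality we use the fact that two points of $X$ are joined by three well separated paths. The number three is suggested by the role of $3$-connected graphs in \cite{AFGZ,CDT}. The paths give three de Leeuw representations of $Tm_{xy}$ that are almost independent of each other. The main difficulty is that nothing ties these measures to a place or a scale in $N$. They could be spread over many scales, or over a set on which every Lipschitz function is nearly constant, such as a high-dimensional sphere. We therefore measure their size by means of Lipschitz functions only, in the manner of Gromov's observable diameter \cite{Gromov}.

After fixing notation, we construct the three representations in Section \ref{sec:segments}. In Section \ref{sec:triples} we prove that they live at a single scale. In Section \ref{sec:points} we show that this scale decays geometrically as $y$ approaches $x$, which produces the map $\varphi$. The estimate for molecules is proved in Section \ref{sec:molecules}, and Section \ref{sec:applications} contains the applications to Banach spaces.

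\subsection{Notation and preliminaries}

Scalars are real. We write $\Lip(N)$ for the space of all Lipschitz functions on $N$ and $B_{\Lip(N)}$ for the set of $1$-Lipschitz ones. An element $n\in\lipfree{N}$ acts on $H\in\Lip(N)$ through $H-H(0)$, and $\ker n$ denotes the kernel of this action. On bounded subsets of $\Lip_0(N)$, the weak$^*$ topology is that of pointwise convergence.

Let $\wt{N}$ be the set of pairs of distinct points of $N$, and let $\bwt{N}$ be its Stone--\v{C}ech compactification. For $H\in\Lip(N)$, the functions
$$
\Phi H(z,z')=\frac{H(z)-H(z')}{d(z,z')},\qquad H^{(1)}(z,z')=H(z),\qquad H^{(2)}(z,z')=H(z')
$$
extend continuously to $\bwt{N}$, the last two with values in $[-\infty,\infty]$. We put
$$
\mx{H}=\max\set{|H^{(1)}|,|H^{(2)}|}.
$$
A positive Radon measure $\mu$ on $\bwt{N}$ \emph{represents} $n\in\lipfree{N}$ if $\duality{n,H}=\int\Phi H\,d\mu$ for all $H\in\Lip(N)$. These are the positive de Leeuw representations of $n$ \cite{deLeeuw}. Each $n$ has one with $\norm{\mu}=\norm{n}$ \cite[Proposition 2.1]{APS1}.

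A non-strict inequality between continuous functions holds on an open subset of $\bwt{N}$ as soon as it holds at the points of $\wt{N}$ in that subset. For instance, bounded $G,H\in\Lip(N)$ satisfy
\begin{equation}
\label{eq:leibniz}
\Phi(GH)=G^{(1)}\Phi H+H^{(2)}\Phi G=G^{(2)}\Phi H+H^{(1)}\Phi G .
\end{equation}
The truncations $t_RH=\max\set{-R,\min\set{H,R}}$ satisfy
\begin{equation}
\label{eq:truncation}
\abs{\Phi t_RH}\leq\abs{\Phi H},\qquad \abs{\Phi(H-t_RH)}\leq\abs{\Phi H},\qquad \Phi t_RH=\Phi H\ \text{ on }\set{\mx{H}<R}.
\end{equation}
Since $\abs{s-1}=2(s-1)^+-(s-1)$ for $s\in\RR$, it follows that, for any positive measure $\mu$,
\begin{equation}
\label{eq:calibration}
\int\abs{\Phi t_RH-1}d\mu\leq 2\int\abs{\Phi H-1}d\mu+\abs{\int(\Phi t_RH-1)\,d\mu}.
\end{equation}

We write $A\lesssim B$ or $A=O(B)$ when $\abs{A}\leq CB$ for an absolute constant $C$. The phrase ``$\ep$ is small'' means that $\ep$ is below an absolute threshold, which will be lowered finitely many times.

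\section{Representations along segments}
\label{sec:segments}

Until the end of Section \ref{sec:molecules}, $X$ is a Banach space with $\dim X\geq 2$, $N$ is a complete metric space, $0<\ep\leq 1$, and $T:\lipfree{X}\to\lipfree{N}$ is a surjective linear map such that
\begin{equation}
\label{eq:T}
(1+\ep)^{-1}\norm{m}\leq\norm{Tm}\leq\norm{m}\qquad\text{for all }m\in\lipfree{X}.
\end{equation}
Every isomorphism of distortion at most $1+\ep$ has a multiple of this form. For $h\in\Lip(X)$, define $\wh{h}\in\Lip_0(N)$ by $\duality{Tm,\wh{h}}=\duality{m,h}$. The map $h\mapsto\wh{h}$ is linear and $\lipnorm{\wh{h}}\leq(1+\ep)\lipnorm{h}$. Every $H\in\Lip(N)$ differs by a constant from some $\wh{h}$ with $\lipnorm{h}\leq\lipnorm{H}$.

By a \emph{segment} $e=[x,y]$ we mean an affine segment in $X$, oriented from $x$ to $y\neq x$. We write $\abs{e}=\norm{x-y}$ and $m_e=m_{xy}$. The \emph{dyadic parts} of $e$ of generation $j$ are obtained by dividing $e$ into $2^j$ equal pieces.

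For $u\neq v\in X$, fix a measure $\mu_{uv}$ that represents $T(\delta(u)-\delta(v))$ and has mass at most $\norm{u-v}$. We take $\mu_{vu}$ to be the image of $\mu_{uv}$ under the exchange of coordinates. Given $e$ and a large $k\in\NN$, let $\nu_e^k$ be the sum of the measures $\mu_{uv}$ over the dyadic parts $[u,v]$ of $e$ whose length lies in $(2^{-k-1},2^{-k}]$. Let $\nu_e$ be the weak$^*$ limit of $(\nu_e^k)_k$ along a fixed free ultrafilter on $\NN$. Then $\nu_e$ represents $\abs{e}Tm_e$, and
$$
(1+\ep)^{-1}\abs{e}\leq\norm{\nu_e}\leq\abs{e},\qquad \nu_e=\nu_{e'}+\nu_{e''},
$$
where $e',e''$ are the halves of $e$. Reversing $e$ exchanges the coordinates, so it does not affect the distribution of $\mx{H}$ under $\nu_e$.

We say that $h\in\Lip(X)$ is \emph{locally constant along $e$} if all but finitely many points of $e$ have a neighbourhood in $X$ on which $h$ is constant. The next lemma is an approximate form of \cite[Lemma 2.3]{APS1}. The truncated distance function in its proof comes from an argument of Weaver \cite{Weaver18}; see also \cite[Proposition 3.1]{ACV}.

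\begin{lemma}
\label{lm:local}
Let $e=[x,y]$ be a segment.
\begin{enumerate}[label={\upshape{(\alph*)}}]
\item If $h$ is locally constant along $e$, then $\int|\Phi\wh{h}|\,d\nu_e\leq 2\ep\abs{e}\lipnorm{h}$.
\item If $f\in B_{\Lip(X)}$ and $f(x)-f(y)=\abs{e}$, then $\int|\Phi\wh{f}-1|\,d\nu_e\leq 2\ep\abs{e}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Assume that $\lipnorm{h}=1$. Let $\ell=\norm{u-v}$, and suppose that $h$ is constant on the closed ball $B(u,2\ell)$. Put $f(z)=-\min\set{\norm{z-u},\ell}$. We claim that $\lipnorm{f\pm\frac12h}\leq 1$. Since $f$ is constant outside $B(u,\ell)$, we only need to consider $z\in B(u,\ell)$ and $z'\notin B(u,2\ell)$. For these points,
$$
\norm{z-z'}\geq 2\ell-\norm{z-u}\geq 2\abs{f(z)-f(z')},
$$
and the claim follows. Hence $|\Phi\wh{f}|+\frac12|\Phi\wh{h}|\leq 1+\ep$ on $\bwt{N}$. As $\int\Phi\wh{f}\,d\mu_{uv}=\ell$ and $\norm{\mu_{uv}}\leq\ell$, we obtain $\int|\Phi\wh{h}|\,d\mu_{uv}\leq 2\ep\ell$. By compactness, this applies to all the pieces in the definition of $\nu_e^k$ except for some whose total length tends to $0$ as $k\to\infty$. Now pass to the limit.

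(b) The function $1+\ep-\Phi\wh{f}$ is non-negative, and its integral is at most $\ep\abs{e}$.
\end{proof}

Let $e=[x,y]$. Choose $p\in X$ whose distance to the line through $e$ is at least $\abs{e}/10$ and whose distance to $e$ is at most $2\abs{e}$, and put $q=x+y-p$. The union $\Gamma$ of the three paths
$$
\gamma_1=[x,y],\qquad\gamma_2=[x,p]\cup[p,y],\qquad\gamma_3=[x,q]\cup[q,y]
$$
will be called a \emph{frame} on $e$. It has five \emph{edges}, namely $e$ and four \emph{sides} of length between $\abs{e}/10$ and $3\abs{e}$. Frames exist because $\dim X\geq 2$. For $s,t\in\RR$, the norm of $s(y-x)+t(p-x)$ is at least $\abs{t}\abs{e}/10$ and at least $(\abs{s}-3\abs{t})\abs{e}$. So $\Gamma$ is the image of a Euclidean square with one diagonal under an affine map of absolutely bounded distortion. In particular, the path distance in $\Gamma$ is at most an absolute multiple $Q$ of the norm distance.

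\begin{lemma}
\label{lm:gluing}
For each edge $\alpha$ of a frame, let $g_\alpha:X\to\RR$ be $L$-Lipschitz, and suppose that $g_\alpha$ and $g_{\alpha'}$ agree at any common vertex of $\alpha$ and $\alpha'$. Then there is $h\in\Lip(X)$ with $\lipnorm{h}\lesssim L$ that agrees with each $g_\alpha$ on an open set containing the relative interior of $\alpha$.
\end{lemma}

\begin{proof}
For $w$ in the relative interior of $\alpha$, take the open ball with centre $w$ whose radius is a quarter of the distance from $w$ to the other edges. Let $U_\alpha$ be the union of these balls. Suppose that $z\in U_\alpha$ and $z'\in U_{\alpha'}$ with $\alpha\neq\alpha'$, and let $w,w'$ be the corresponding centres. Then $\norm{z-w}+\norm{z'-w'}\leq\frac12\norm{w-w'}$, so $\norm{z-z'}\geq\frac12\norm{w-w'}>0$ and
$$
\abs{g_\alpha(z)-g_{\alpha'}(z')}\leq(\tfrac12+Q)L\norm{w-w'}\leq(1+2Q)L\norm{z-z'}.
$$
Thus the function equal to $g_\alpha$ on each $U_\alpha$ is well defined and $(1+2Q)L$-Lipschitz. Extend it to $X$ by McShane's theorem.
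\end{proof}

We shall use this in two ways. First, suppose that $h\in\Lip(X)$ and $h(x)=h(y)$. For $j=2,3$, let $h_j$ be obtained by gluing $h-h(x)$ on $\gamma_j$ to $0$ on the other edges, and put $h_1=h-h_2-h_3$. Then
\begin{equation}
\label{eq:splitting}
\begin{gathered}
h=h_1+h_2+h_3,\qquad\lipnorm{h_j}\lesssim\lipnorm{h},\\
h_j\text{ is locally constant along the edges of }\gamma_i\text{ for }i\neq j .
\end{gathered}
\end{equation}

Second, let $g:\Gamma\to\RR$ be continuous and piecewise affine, with slopes bounded by $L$. On an edge $\alpha=[u,v]$, write $g=\psi\circ f$, where $f\in S_{X^*}$ norms $u-v$ and $\psi:\RR\to\RR$ is piecewise affine and $L$-Lipschitz. Glue the functions $\psi\circ f$ to obtain $h$, and call $G=\wh{h}$ a \emph{lift} of $g$. Then $\lipnorm{G}\lesssim L$. If $g$ decreases at a constant rate $\lambda\in\RR$ along a dyadic part $\alpha'$ of $\alpha$, then $h-\lambda f$ is locally constant along $\alpha'$. Lemma \ref{lm:local} therefore gives
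\begin{equation}
\label{eq:lift}
\int\abs{\Phi G-\lambda}d\nu_{\alpha'}\lesssim\ep L\abs{\alpha'}.
\end{equation}

The following definition collects what a frame tells us about $N$.

\begin{definition}
\label{df:triple}
Let $\Lambda\geq 1$ and $\eta>0$. A \emph{$(\Lambda,\eta)$-triple} on $N$ consists of positive measures $\nu_1,\nu_2,\nu_3$ on $\bwt{N}$, of mass between $\frac12$ and $\Lambda$, that represent the same $n\in\lipfree{N}$ and have the following properties.
\begin{enumerate}[label={\upshape{(T\arabic*)}}]
\item For each $j$ there is $F_j\in\Lip(N)$ with $\lipnorm{F_j}\leq\Lambda$ and $\int\abs{\Phi F_j-1}d\nu_j\leq\eta$.
\item Each $H\in\ker n$ is a sum $H_1+H_2+H_3$ with $\lipnorm{H_j}\leq\Lambda\lipnorm{H}$ and $\int\abs{\Phi H_j}d\nu_i\leq\eta\lipnorm{H}$ for $i\neq j$.
\item The measure $\sigma=\nu_1+\nu_2+\nu_3$ satisfies $\sigma(\mx{d(\cdot,0)}=\infty)\leq\eta$.
\end{enumerate}
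\end{definition}

\begin{proposition}
\label{pr:frame_triple}
There is an absolute constant $\Lambda$ such that, for any frame on a segment $e=[x,y]$, the measures
$$
\nu_1=\frac{\nu_e}{\abs{e}},\qquad\nu_2=\frac{\nu_{[x,p]}+\nu_{[p,y]}}{\abs{e}},\qquad\nu_3=\frac{\nu_{[x,q]}+\nu_{[q,y]}}{\abs{e}}
$$
form a $(\Lambda,\Lambda\ep)$-triple representing $n=Tm_e$.
\end{proposition}

\begin{proof}
The three measures represent $Tm_e$ and have mass between $\frac12$ and $6$. For (T1), lift a function on $\Gamma$ that is affine on each edge, has absolutely bounded slopes, and decreases at rate $1$ along $\gamma_j$. Property (T2) follows from \eqref{eq:splitting} and Lemma \ref{lm:local}(a).

For (T3), note that each $H\in B_{\Lip_0(N)}$ is a pointwise limit of $1$-Lipschitz functions with bounded support, obtained by clamping $H$ between $\pm(R-d(\cdot,0))^+$. So for each edge $\alpha$ there is $H\in B_{\Lip_0(N)}$ with bounded support such that $\int\Phi H\,d\nu_\alpha\geq(1-2\ep)\abs{\alpha}$. The function $\Phi H$ vanishes on the set where $\mx{d(\cdot,0)}=\infty$. Hence that set has $\nu_\alpha$-measure at most $2\ep\abs{\alpha}$.
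\end{proof}

This value of $\Lambda$ is fixed from now on.

\section{The radius of a triple}
\label{sec:triples}

In this section we work with an abstract $(\Lambda,\eta)$-triple, using the notation of Definition \ref{df:triple}. Our first observation is that a weight which acts in the same way on two of the measures can only multiply $n$ by a scalar, up to a small error.

\begin{lemma}
\label{lm:weights}
Let $w$ be a Borel function on $\bwt{N}$ with $\abs{w}\leq 1$, and let $i\neq j$. Suppose that $\abs{\int w\,\Phi H\,d(\nu_i-\nu_j)}\leq\lambda$ for all $H\in B_{\Lip(N)}$. Then
$$
\abs{\int w\,\Phi H\,d\nu_i}\leq(\Lambda\lambda+3\eta)\lipnorm{H}\qquad\text{for all }H\in\ker n .
$$
\end{lemma}

\begin{proof}
Let $\lipnorm{H}\leq 1$ and apply (T2). Replacing $H$ by $H_i$ changes the integral by at most $2\eta$. Replacing $\nu_i$ by $\nu_j$ then changes it by at most $\Lambda\lambda$, and what remains is at most $\eta$ in absolute value.
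\end{proof}

For $R>0$, put
$$
\tau(R)=\sup_{H\in B_{\Lip(N)}}\ \min_{c\in\RR}\ \sigma(\mx{H-c}>R).
$$
The minimum exists because $c\mapsto\sigma(\mx{H-c}\leq R)$ is upper semicontinuous and vanishes at infinity. The function $\tau$ is non-increasing. Let $\tau_0=1/(48\Lambda)$, and define the \emph{radius} of the triple by
$$
r=\inf\set{R>0\,:\,\tau(R)\leq\tau_0}.
$$
The next result says that the triple has almost no mass at scales much larger than $r$. Its proof is a hole-filling argument in the sense of Widman \cite{Widman}.

\begin{proposition}
\label{pr:tail}
There is an absolute constant $a>0$ with the following property. If $\eta\leq\tau_0/2$, then $0<r<\infty$, and for every $H\in B_{\Lip(N)}$ there is $c\in\RR$ such that
\begin{equation}
\label{eq:tail}
\sigma(\mx{H-c}\geq R)\lesssim(r/R)^a+\eta\qquad\text{for all }R>0 .
\end{equation}
\end{proposition}

We call such a number $c$ a \emph{centre} of $H$. Centres of other Lipschitz functions are defined by scaling.

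\begin{proof}
By (T3) we have $\lim_{R\to\infty}\tau(R)\leq\eta$, so $r<\infty$. Fix $R$ with $\tau(R)\leq\tau_0$. For every $V\in B_{\Lip(N)}$,
\begin{equation}
\label{eq:recentre}
\sigma(\mx{V}\leq R)>\tau_0\quad\Longrightarrow\quad\sigma(\mx{V}>3R)\leq\tau(R).
\end{equation}
Indeed, if $\sigma(\mx{V-c}>R)\leq\tau(R)$, then the sets $\set{\mx{V}\leq R}$ and $\set{\mx{V-c}\leq R}$ meet, and so $\abs{c}\leq 2R$.

Let $K\geq 10$ be a constant to be chosen later. Pick $U\in B_{\Lip(N)}$ with $\min_c\sigma(\mx{U-c}>KR)\geq\tau(KR)-\eta$, and add a constant to $U$ so that $\sigma(\mx{U}>R)\leq\tau(R)$. The open set $W=\set{\mx{U}>KR}$ satisfies
$$
\tau(KR)-\eta\leq\sigma(W)\leq\tau(R).
$$
Put $\Delta=\tau(R)-\sigma(W)$.

Let $H\in B_{\Lip(N)}$, and add a constant so that $\sigma(\mx{H}>R)\leq\tau(R)$. Since $\norm{\sigma}\geq\frac32$, we can apply \eqref{eq:recentre} to $V=\max\set{\abs{U},\abs{H}}$. The set $\set{\mx{V}>3R}$ contains $W$, and therefore
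$$
\sigma\big(\set{\mx{V}>3R}\setminus W\big)\leq\Delta .
$$
Define
$$
H^\flat=\min\set{1,(5-\abs{U}/R)^+}\cdot t_{4R}H .
$$
Then $\lipnorm{H^\flat}\leq 5$, $\|H^\flat\|_\infty\leq 4R$, and $\Phi H^\flat=\Phi H$ on $\set{\mx{V}\leq 3R}$. Moreover $|\Phi H^\flat|\leq 4/(K-5)$ on $W$, because $H^\flat$ vanishes where $\abs{U}\geq 5R$. It follows that, for each $j$,
$$
\abs{\duality{n,H^\flat}-\int_{\bwt{N}\setminus W}\Phi H\,d\nu_j}\leq E,\qquad\text{where}\quad E=6\Delta+\frac{4\sigma(W)}{K-5}.
$$
All three measures represent $n$, so $\abs{\int_W\Phi H\,d(\nu_i-\nu_j)}\leq 2E$ for all $H\in B_{\Lip(N)}$. Lemma \ref{lm:weights} now gives
\begin{equation}
\label{eq:outer}
\abs{\int_W\Phi H\,d\nu_j}\leq(2\Lambda E+3\eta)\lipnorm{H}\qquad\text{for }H\in\ker n,\ j=1,2,3 .
\end{equation}

Let $P=(F_1/\Lambda)^\flat$. By (T1),
$$
\duality{n,P}\geq\frac{\frac12-\eta}{\Lambda}-6\tau_0\geq\frac{1}{4\Lambda}.
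$$
This already shows that $r>0$. Otherwise $R$ could be taken arbitrarily small, and the corresponding functions $P-P(0)$ would tend to $0$ weak$^*$.

Write $F_j=sP+H$ with $H\in\ker n$, so that $\abs{s}+\lipnorm{H}\lesssim 1$. By (T1), \eqref{eq:outer} and the bound on $\Phi P$ in $W$,
$$
\nu_j(W)\leq\int_W\Phi F_j\,d\nu_j+\eta\lesssim\Delta+\frac{\sigma(W)}{K-5}+\eta ,
$$
where the implied constant does not depend on $K$. Sum over $j$, and choose $K$ so large that the middle term can be absorbed. We obtain $\sigma(W)\leq C(\tau(R)-\sigma(W)+\eta)$ with $C$ absolute. With $\theta=C/(C+1)<1$, this yields
$$
\tau(KR)\leq\theta\,\tau(R)+2\eta .
$$
Iterating from $R=2r$, we get $\tau(R)\lesssim(r/R)^a+\eta$ for all $R\geq 2r$, where $K^{-a}=\theta$.

Finally, given $H\in B_{\Lip(N)}$, choose $c$ with $\sigma(\mx{H-c}>2r)\leq\tau_0$. By \eqref{eq:recentre}, $\sigma(\mx{H-c}>3R)\leq\tau(R)$ for all $R\geq 2r$. This proves \eqref{eq:tail}, which is trivial when $R\lesssim r$.
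\end{proof}

The next two results are most easily stated for sequences. Consider a sequence of $(\Lambda,\eta_k)$-triples on spaces $N_k$, with $\eta_k\to 0$. We suppress the index $k$, and limits are taken as $k\to\infty$. A \emph{test function} is a sequence of functions $H\in\Lip(N_k)$ with uniformly bounded Lipschitz constants. We write ``$H\to 0$ on $\nu$'' if $\nu(\mx{H}>s)\to 0$ for every $s>0$. We say that $H$ is \emph{flat on $\nu$} if $H-c\to 0$ on $\nu$ for some sequence of constants $c$.

Multiplying the metric and all functions by the same factor does not change $\Phi$. So we are free to normalise the radius by rescaling $N_k$.

\begin{lemma}
\label{lm:flat}
Suppose that $r\leq 1$. If $G$ is a test function and $\int\abs{\Phi G}d(\nu_i+\nu_j)\to 0$ for some $i\neq j$, then $G$ is flat on $\nu_i$.
\end{lemma}

\begin{proof}
We may assume that $0$ is a centre of $G$ and of $F_i$. Put $w=\frac2\pi\arctan G$, so that $\abs{w}\leq 1$ and $\abs{\Phi w}\leq\abs{\Phi G}$. Let $H\in B_{\Lip(N)}$ have centre $0$. Compute $\duality{n,w\,t_RH}$ from both $\nu_i$ and $\nu_j$, using \eqref{eq:leibniz}. Together with \eqref{eq:truncation} and \eqref{eq:tail}, this gives
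$$
\abs{\int w^{(1)}\Phi H\,d(\nu_i-\nu_j)}\lesssim R^{-a}+\eta+R\int\abs{\Phi G}d(\nu_i+\nu_j).
$$
As $R$ is arbitrary, the left-hand side tends to $0$ uniformly over $H\in B_{\Lip(N)}$. Let
$$
\bar w=\frac{1}{\duality{n,F_i}}\int w^{(1)}\Phi F_i\,d\nu_i ,
$$
which is bounded by (T1). The functional $H\mapsto\int(w^{(1)}-\bar w)\Phi H\,d\nu_i$ vanishes at $F_i$, and its norm on $\ker n$ tends to $0$ by Lemma \ref{lm:weights}. Hence it tends to $0$ on every test function.

Apply this to $(w-\bar w)\,t_RF_i$ with $R$ fixed. By \eqref{eq:leibniz} and the hypothesis,
$$
\int(w^{(1)}-\bar w)^2\,\Phi t_RF_i\,d\nu_i\to 0 .
$$
Comparing the two expressions in \eqref{eq:leibniz}, we also get
$$
\int|w^{(1)}-w^{(2)}|\,\abs{\Phi t_RF_i}d\nu_i\leq 2R\int\abs{\Phi w}d\nu_i\to 0 .
$$
By (T1) and \eqref{eq:tail}, $\limsup\int\abs{\Phi t_RF_i-1}d\nu_i\lesssim R^{-a}$. Letting $R\to\infty$, we conclude that $w-\bar w\to 0$ on $\nu_i$. Now \eqref{eq:tail}, applied to $G$, forces $\limsup\abs{\bar w}<1$. Therefore $G-\tan(\pi\bar w/2)\to 0$ on $\nu_i$.
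\end{proof}

So far two measures would have been enough. The third one is needed to show that $n$ cannot be normed at a scale much smaller than $r$.

\begin{proposition}
\label{pr:nondegenerate}
If $G$ is a test function and $\int\abs{\Phi G-1}d\nu_1\to 0$, then $\liminf\norm{G}_\infty/r>0$.
\end{proposition}

\begin{proof}
Suppose not. After passing to a subsequence and rescaling, we have $r=1$ and $\norm{G}_\infty\to 0$.

\begin{claim}
Suppose that there is a test function $G_i$ with $\norm{G_i}_\infty\to 0$ and $\int\abs{\Phi G_i-1}d\nu_i\to 0$. If a test function $H$ satisfies $H\to 0$ on $\nu_j$ for some $j$, then $H\to 0$ on $\nu_i$.
\end{claim}

Indeed, let $w=\min\set{\abs{H},1}$ and $l\in\set{1,2}$. By \eqref{eq:leibniz},
$$
\int w^{(l)}d\nu_i=\duality{n,wG_i}+o(1)=\int w^{(l)}\Phi G_i\,d\nu_j+o(1)\to 0 ,
$$
which proves the Claim.

The Claim applies to $i=1$ with $G_1=G$. Since $\duality{n,G}=\norm{\nu_1}+o(1)$, property (T2) lets us write any test function as $H=sG+H_1+H_2+H_3$ with $s$ bounded. By Lemma \ref{lm:flat}, each $H_j$ is flat on the two measures $\nu_i$ with $i\neq j$. By the Claim, it is flat on $\nu_1$. So every test function is flat on $\nu_1$.

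Now let $i\in\set{2,3}$. As $F_i$ is flat on $\nu_1$, there are constants $c$ and $s\to 0$ such that $\nu_1(\mx{F_i-c}\geq s)\to 0$. Put $G_i=t_s(F_i-c)$. Using first $\nu_1$ and then (T1), we find that
$$
\int\Phi G_i\,d\nu_i=\duality{n,G_i}=\duality{n,F_i}+o(1)=\norm{\nu_i}+o(1).
$$
By \eqref{eq:calibration}, $\int\abs{\Phi G_i-1}d\nu_i\to 0$, so the Claim applies to $i$ as well. Consequently every test function is flat on $\sigma$. But $r=1$ gives $\tau(\frac12)>\tau_0$, so there is a test function $H$ with $\min_c\sigma(\mx{H-c}>\frac12)>\tau_0$ for all $k$. This is a contradiction.
\end{proof}

We return to a single triple. By Proposition \ref{pr:nondegenerate}, there is an absolute constant $\kappa\in(0,\tau_0/2]$ such that every $(\Lambda,\eta)$-triple with $\eta\leq\kappa$ satisfies
\begin{equation}
\label{eq:kappa}
G\in B_{\Lip(N)}\quad\text{and}\quad\int\abs{\Phi G-1}d\nu_1\leq\kappa\qquad\Longrightarrow\qquad\norm{G}_\infty\geq\kappa r .
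\end{equation}

\section{Recovering the points of the metric space}
\label{sec:points}

We now apply these results to the triples from Proposition \ref{pr:frame_triple}, assuming throughout that $\ep$ is small. Define the \emph{scale} of a segment $e$ by
$$
\rho(e)=\inf\set{\norm{G}_\infty\,:\,G\in B_{\Lip(N)},\ \duality{Tm_e,G}\geq 1-\kappa}.
$$
It does not depend on the orientation of $e$.

\begin{lemma}
\label{lm:scale}
Let $r$ be the radius of the triple given by a frame on $e$. Then $\kappa r\leq\rho(e)$. If $\alpha$ is $e$, a half of $e$, or a side of the frame, then $\rho(\alpha)\lesssim r$.
\end{lemma}

\begin{proof}
Any $G$ in the definition of $\rho(e)$ satisfies $\int\abs{\Phi G-1}d\nu_1=\norm{\nu_1}-\duality{Tm_e,G}\leq\kappa$. So the first assertion follows from \eqref{eq:kappa}. For the second, take $F\in B_{\Lip(N)}$ with centre $0$ and $\duality{Tm_\alpha,F}\geq 1-\ep$. Since $\nu_\alpha\leq\abs{e}\sigma$ and $\abs{\alpha}\geq\abs{e}/10$,
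$$
\duality{Tm_\alpha,t_RF}\geq 1-\ep-10\,\sigma(\mx{F}\geq R).
$$
By \eqref{eq:tail}, this is at least $1-\kappa$ when $R$ is a large absolute multiple of $r$.
\end{proof}

In particular, $0<\rho(e)<\infty$. Fix one frame on each segment $e$, and for $H\in B_{\Lip(N)}$ let $c_e(H)$ be a centre of $H$ for the corresponding triple. We use the same numbers for both orientations of $e$. Then
\begin{equation}
\label{eq:tail_e}
\nu_e(\mx{H-c_e(H)}>R)\lesssim\big((\rho(e)/R)^a+\ep\big)\abs{e}\qquad\text{for all }R>0 .
\end{equation}
If $\alpha$ is a half of $e$ or a side of any frame on $e$, then
\begin{equation}
\label{eq:one_step}
\rho(\alpha)\lesssim\rho(e)\qquad\text{and}\qquad\abs{c_\alpha(H)-c_e(H)}\lesssim\rho(e).
\end{equation}
The first estimate comes from Lemma \ref{lm:scale}. For the second, let $c$ be a centre of $H$ for the frame in question, and let $R$ be a large multiple of $\rho(e)$. The sets $\set{\mx{H-c}>R}$ and $\set{\mx{H-c_\alpha(H)}>R}$ each have $\nu_\alpha$-measure less than $\abs{\alpha}/4$. Their complements therefore meet, and $\abs{c-c_\alpha(H)}\leq 2R$. The same holds with $e$ in place of $\alpha$.

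The key step is to show that short parts of a segment have a strictly smaller scale.

\begin{proposition}
\label{pr:decay}
There is an absolute constant $k_0\in\NN$ such that, if $\ep$ is small, then $\rho(\alpha)\leq\frac12\rho(e)$ for every segment $e$ and every dyadic part $\alpha$ of $e$ of generation $k_0$.
\end{proposition}

\begin{proof}
Suppose not. Then for every large $k$ we can find $X$, $N$ and $T$ with $\ep\leq 4^{-k}$, a segment $e$, and a dyadic part $\alpha$ of generation $k$ such that $\rho(\alpha)>\frac12\rho(e)$. We use the sequential notation of Section \ref{sec:triples}. Rescale $N$, and $T$ accordingly, so that $\rho(e)=\kappa$. The triple given by a frame on $e$ then has radius at most $1$. Put $\lambda=2^{-k}$, so that $\ep=o(\lambda)$. Let $e'$ be the half of $e$ that does not contain $\alpha$, and write
$$
\nu_1=\mu+\mu'+\mu'',\qquad\text{where}\quad\mu=\frac{\nu_\alpha}{\abs{e}},\quad\mu'=\frac{\nu_{e'}}{\abs{e}} .
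$$

Let $g$ be the function on the frame that vanishes on $\gamma_2\cup\gamma_3$, decreases at rate $1$ along $\alpha$, increases at rate $2\lambda$ along $e'$, and has slope $0$ on the rest of $e$. This is possible because $\abs{\alpha}=2\lambda\abs{e'}$. Let $G$ be a lift of $g$. By \eqref{eq:lift},
\begin{equation}
\label{eq:decay_lift}
\int\abs{\Phi G-1}d\mu+\int\abs{\Phi G+2\lambda}d\mu'+\int\abs{\Phi G}d(\mu''+\nu_2)=o(\lambda).
\end{equation}
In particular $\int\abs{\Phi G}d(\nu_1+\nu_2)\to 0$, so $G$ is flat on $\nu_1$ by Lemma \ref{lm:flat}. After subtracting constants from $G$, we can choose $s\to 0$ with $\nu_1(\mx{G}\geq s)\to 0$. By \eqref{eq:truncation} and \eqref{eq:decay_lift},
$$
\int\Phi t_sG\,d\nu_1=\int\Phi t_sG\,d\nu_2=o(\lambda),\qquad\int\Phi t_sG\,d\mu''=o(\lambda),
$$
and
$$
\int\Phi t_sG\,d\mu'=-2\lambda\norm{\mu'}+O\big(\lambda\,\mu'(\mx{G}\geq s)\big)+o(\lambda)=-\lambda+o(\lambda).
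$$
Hence $\int\Phi t_sG\,d\mu=\lambda+o(\lambda)$. Since $\mu/\lambda=\nu_\alpha/\abs{\alpha}$, it follows from \eqref{eq:calibration} and \eqref{eq:decay_lift} that
$$
\frac{1}{\abs{\alpha}}\int\abs{\Phi t_sG-1}d\nu_\alpha\to 0 .
$$
By Lemma \ref{lm:scale}, the radius of a triple given by a frame on $\alpha$ is at least an absolute multiple of $\rho(\alpha)>\kappa/2$. As $\norm{t_sG}_\infty\to 0$, this contradicts Proposition \ref{pr:nondegenerate}.
\end{proof}

\begin{corollary}
\label{cr:neighbours}
There is an absolute constant $b>0$ such that
$$
\rho(\alpha)\lesssim(\abs{\alpha}/\abs{e})^b\rho(e)\qquad\text{and}\qquad\abs{c_\alpha(H)-c_e(H)}\lesssim\rho(e)\quad\text{for }H\in B_{\Lip(N)}
$$
in each of the following cases:
\begin{enumerate}[label={\upshape{(\roman*)}}]
\item $\alpha$ is a dyadic part of $e$;
\item $\alpha$ has an endpoint in common with $e$, and $\abs{\alpha}\leq 2\abs{e}$.
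\end{enumerate}
\end{corollary}

\begin{proof}
In case (i), Proposition \ref{pr:decay} and \eqref{eq:one_step} give the first estimate with $b=1/k_0$. The second follows by summing \eqref{eq:one_step} over the dyadic parts that contain $\alpha$.

In case (ii), by (i) we may replace $e$ with a dyadic part at the common endpoint, and so assume that $\frac12\abs{e}\leq\abs{\alpha}\leq 2\abs{e}$. For ease of notation, let $e=[0,y]$ and $\alpha=[0,z]$. A two-dimensional subspace containing $y$ and $z$ has a Euclidean norm with $\abs{\cdot}_2\leq\norm{\cdot}\leq\sqrt2\abs{\cdot}_2$. Choose $p$ in this subspace with $\norm{p}=\norm{y}$, making a Euclidean angle of at least $\pi/4$ with both lines $\RR y$ and $\RR z$. Then $\dist(p,\RR y)\geq\frac12\norm{y}$ and $\dist(z,\RR p)\geq\frac14\norm{p}$. So $[0,p]$ is a side of a frame on $e$, and $\alpha$ is a side of a frame on $[0,p]$. Apply \eqref{eq:one_step} twice.
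\end{proof}

We can now locate the measures $\nu_e$ in $N$.

\begin{proposition}
\label{pr:phi}
There are a map $\varphi:X\to N$ and an absolute constant $C_1$ such that, for every segment $e$ and each endpoint $x$ of $e$,
\begin{enumerate}[label={\upshape{(\alph*)}}]
\item $\abs{c_e(H)-H(\varphi(x))}\lesssim\rho(e)$ for all $H\in B_{\Lip(N)}$;
\item $\nu_e\big(\mx{d(\cdot,\varphi(x))}>C_1\rho(e)\big)\lesssim\ep\abs{e}$.
\end{enumerate}
In particular, $d(\varphi(x),\varphi(y))\lesssim\rho([x,y])$.
\end{proposition}

\begin{proof}
Fix $x\in X$, and let $e$ range over the segments with endpoint $x$. By Corollary \ref{cr:neighbours}(ii), as $\abs{e}\to 0$ we have $\rho(e)\to 0$, and $c_e(H)$ converges to a limit $L(H)$ for each $H\in B_{\Lip(N)}$. Moreover $\abs{c_e(H)-L(H)}\lesssim\rho(e)$. By \eqref{eq:tail_e}, there is an absolute constant $C_0$ such that
\begin{equation}
\label{eq:L}
\nu_e\big(\mx{H-L(H)}\geq C_0\rho(e)\big)\leq\abs{e}/10 .
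\end{equation}
The complements of any three such sets have a non-empty open intersection, which must meet $\wt{N}$. Taking $e$ short, we see that
\begin{equation}
\label{eq:three}
\inf_{z\in N}\ \max_{i=1,2,3}\abs{H_i(z)-L(H_i)}=0\qquad\text{for all }H_1,H_2,H_3\in B_{\Lip(N)} .
\end{equation}
In particular $L$ is non-negative on non-negative functions and commutes with the minimum of two functions. By induction, it commutes with finite minima.

To prove (a), we show that $L$ is the evaluation at a point. Given $e$, choose $G\in B_{\Lip(N)}$ with $\norm{G}_\infty\leq 2\rho(e)$ and $\duality{Tm_e,G}\geq 1-\kappa\geq\frac45$. Choose a finite set $A\subset N$ containing $0$ such that $Tm_e$ is within $\frac1{10}$ of the span of $\delta(A)$. Put
$$
D=d(\cdot,A),\qquad G'=G\cdot\min\set{1,\frac{D}{2\rho(e)}} .
$$
The function $G'$ is $2$-Lipschitz and vanishes on $A$, so $\duality{Tm_e,G-G'}\geq\frac35$. As $\lipnorm{G-G'}\leq 3$, the set where $\Phi(G-G')\neq 0$ has $\nu_e$-measure at least $\abs{e}/5$. On that set, $\min\set{D^{(1)},D^{(2)}}\leq 2\rho(e)$. Comparing with \eqref{eq:L}, we get $L(D)\lesssim\rho(e)$. Hence $L(d(\cdot,z))\lesssim\rho(e)$ for some $z\in A$.

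Letting $\abs{e}\to 0$, we obtain points $z_k\in N$ with $s_k=L(d(\cdot,z_k))\to 0$. By \eqref{eq:three},
$$
d(z_k,z_l)\leq s_k+s_l\qquad\text{and}\qquad\abs{L(H)-H(z_k)}\leq s_k\quad\text{for }H\in B_{\Lip(N)} .
$$
Since $N$ is complete, $(z_k)$ converges to a point $\varphi(x)$, and $L(H)=H(\varphi(x))$. This proves (a). Applying (a) at both endpoints with $H=d(\cdot,\varphi(x))$ gives the final assertion.

For (b), take the same $H$. By (a) and Corollary \ref{cr:neighbours}(i), we have $\abs{c_\alpha(H)}\leq(C_1-1)\rho(e)$ for all dyadic parts $\alpha$ of $e$, with $C_1$ absolute. If $\alpha$ has generation $k$, then \eqref{eq:tail_e} gives
$$
\nu_\alpha(\mx{H}>C_1\rho(e))\leq\nu_\alpha(\mx{H-c_\alpha(H)}>\rho(e))\lesssim(2^{-abk}+\ep)\abs{\alpha}.
$$
Sum over the parts of generation $k$ and let $k\to\infty$.
\end{proof}

\section{Isomorphisms of small distortion}
\label{sec:molecules}

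Proposition \ref{pr:phi}(b) confines all but a proportion $O(\ep)$ of $\nu_e$ to a ball of radius $O(\rho(e))$. This allows us to obtain errors that are linear in $\ep$.

\begin{lemma}
\label{lm:linear}
If $g\in\Lip(X)$ is locally constant along $e=[x,y]$, then
$$
\abs{\wh{g}(\varphi(x))-\wh{g}(\varphi(y))}\lesssim\ep\rho(e)\lipnorm{g}.
$$
\end{lemma}

\begin{proof}
Assume that $\lipnorm{g}\leq 1$. For a dyadic part $\alpha$ of $e$ with endpoint $x$, put
$$
B_\alpha=\set{\mx{d(\cdot,\varphi(x))}\leq C_1\rho(\alpha)},\qquad J_\alpha(g)=\frac{1}{\abs{\alpha}}\int_{B_\alpha}\big(\wh{g}^{\,(1)}-\wh{g}(\varphi(x))\big)\,d\nu_\alpha .
$$
Then $J_\alpha$ is linear and $\abs{J_\alpha(g)}\lesssim\rho(\alpha)$. Let $e'$ be the half of $e$ containing $x$, and let $e''$ be the other half. We claim that
\begin{equation}
\label{eq:J}
\abs{J_{e'}(g)-J_e(g)}\lesssim\ep\rho(e).
\end{equation}

Fix a frame on $e$. The function $g$ is constant on $e$, so we can split it as $g_1+g_2+g_3$ by \eqref{eq:splitting}. Note that $g_1=g-g_2-g_3$ is also locally constant along $e$. By linearity, we may therefore assume that $g$ is locally constant along the edges of $\gamma_1$ and of $\gamma_j$, for some $j\in\set{2,3}$.

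Let $G=\wh{g}$. Let $P$ be a lift of the function that vanishes on $\gamma_2\cup\gamma_3$, decreases at rate $1$ along $e'$, and increases at rate $1$ along $e''$. Add constants so that $G$ and $P$ vanish at $\varphi(x)$. Choose $R\lesssim\rho(e)$ with $\mx{G}<R$ and $\mx{P}<R$ on $B_e$. By \eqref{eq:leibniz},
$$
\duality{Tm_e,t_RG\cdot t_RP}=\int\big((t_RG)^{(1)}\Phi t_RP+(t_RP)^{(2)}\Phi t_RG\big)\,d\nu_i\qquad\text{for }i=1,j .
$$
For $i=j$, the right-hand side is $O(\ep\rho(e))$ by Lemma \ref{lm:local}(a) and \eqref{eq:lift}. For $i=1$, the second term contributes $O(\ep\rho(e))$ by Lemma \ref{lm:local}(a). So does the first term outside $B_e$, by Proposition \ref{pr:phi}(b). Applying \eqref{eq:lift} to what remains, we get
$$
\int_{B_e}G^{(1)}d\nu_{e'}-\int_{B_e}G^{(1)}d\nu_{e''}=O(\ep\rho(e)\abs{e}),
$$
that is,
$$
\frac{1}{\abs{e'}}\int_{B_e}G^{(1)}d\nu_{e'}=J_e(g)+O(\ep\rho(e)).
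$$
The symmetric difference of $B_e$ and $B_{e'}$ has $\nu_{e'}$-measure $O(\ep\abs{e})$, and $|G^{(1)}|\lesssim\rho(e)$ on it. This proves \eqref{eq:J}.

Now apply \eqref{eq:J} to the successive dyadic parts of $e$ at $x$. Their scales decay geometrically by Corollary \ref{cr:neighbours}, so summation gives $\abs{J_e(g)}\lesssim\ep\rho(e)$. The same argument works at $y$, with a set $B_e'$ in place of $B_e$. The complement of $B_e\cap B_e'$ has $\nu_e$-measure $O(\ep\abs{e})$, and both integrands are $O(\rho(e))$ on $B_e\cup B_e'$. Subtracting the two estimates, we obtain
$$
\nu_e(B_e\cap B_e')\,\abs{\wh{g}(\varphi(x))-\wh{g}(\varphi(y))}\lesssim\ep\rho(e)\abs{e},
$$
and the lemma follows.
\end{proof}

Recall that a topological embedding $\varphi:X\to N$ is \emph{$\omega$-quasisymmetric}, where $\omega$ is a homeomorphism of $[0,\infty)$, if
$$
d(\varphi(x),\varphi(z))\leq\omega\left(\frac{\norm{x-z}}{\norm{x-y}}\right)d(\varphi(x),\varphi(y))\qquad\text{for all }x,y,z\in X,\ x\neq y .
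$$
Such a map sends bounded sets to bounded sets, and its image is complete because $X$ is; see \cite[Chapter 10]{Heinonen}.

\begin{theorem}
\label{th:molecules}
There are constants $\ep_0,C>0$ and a homeomorphism $\omega$ of $[0,\infty)$ with the following property. Let $X$ be a Banach space with $\dim X\geq 2$, let $N$ be a complete metric space, and let $0<\ep\leq\ep_0$. If a surjective linear map $T:\lipfree{X}\to\lipfree{N}$ satisfies \eqref{eq:T}, then there are an $\omega$-quasisymmetric homeomorphism $\varphi$ of $X$ onto $N$ and a sign $s\in\set{1,-1}$ such that
\begin{equation}
\label{eq:main}
\norm{Tm_{xy}-s\,m_{\varphi(x)\varphi(y)}}\leq C\ep\qquad\text{for all }x\neq y\in X .
\end{equation}
\end{theorem}

\begin{proof}
Let $\varphi$ be given by Proposition \ref{pr:phi}, and fix $e=[x,y]$ and a frame on $e$. Suppose that $h\in B_{\Lip(X)}$ and $h(x)=h(y)$, and split $h$ as in \eqref{eq:splitting}. Apply Lemma \ref{lm:linear} to $h_2$ and $h_3$ along $e$, and to $h_1$ along the sides $[x,p]$ and $[p,y]$. By \eqref{eq:one_step}, we get $|\wh{h}(\varphi(x))-\wh{h}(\varphi(y))|\lesssim\ep\rho(e)$. In other words, the restriction of $\delta(\varphi(x))-\delta(\varphi(y))$ to $\ker Tm_e$ has norm $O(\ep\rho(e))$. By the Hahn--Banach theorem, there is $D_e\in\RR$ such that
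\begin{equation}
\label{eq:D}
\norm{\delta(\varphi(x))-\delta(\varphi(y))-D_e\,Tm_e}\lesssim\ep\rho(e).
\end{equation}

We next show that
\begin{equation}
\label{eq:comparable}
\tfrac15\rho(e)\leq d(\varphi(x),\varphi(y))\lesssim\rho(e).
\end{equation}
Only the lower bound is new. We first claim that some endpoint $z$ of a dyadic part of $e$ satisfies $d(\varphi(x),\varphi(z))>\frac14\rho(e)$. If not, apply Proposition \ref{pr:phi}(b) to all parts $\alpha$ of a generation so large that $C_1\rho(\alpha)\leq\frac14\rho(e)$. This gives
$$
\nu_e\big(\mx{d(\cdot,\varphi(x))}>\tfrac12\rho(e)\big)\lesssim\ep\abs{e}.
$$
Take $F\in B_{\Lip(N)}$ with $F(\varphi(x))=0$ and $\duality{Tm_e,F}\geq 1-\ep$. For $R=\frac34\rho(e)$ we then have $\duality{Tm_e,t_RF}\geq 1-O(\ep)\geq 1-\kappa$, which contradicts the definition of $\rho(e)$.

If $z=y$, then \eqref{eq:comparable} holds. Otherwise, let $\alpha=[x,z]$ and $\alpha'=[z,y]$. Their scales are $O(\rho(e))$ by Corollary \ref{cr:neighbours}(ii). So \eqref{eq:D} gives $\abs{D_\alpha}\geq(\frac14-O(\ep))\rho(e)$ and
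$$
d(\varphi(x),\varphi(y))\geq(1+\ep)^{-1}\norm{D_\alpha m_\alpha+D_{\alpha'}m_{\alpha'}}-O(\ep\rho(e)).
$$
The last norm is at least $\abs{D_\alpha}$, as we see by testing against a $1$-Lipschitz function that norms $m_\alpha$ and is constant on $\alpha'$. This proves \eqref{eq:comparable} for small $\ep$.

By \eqref{eq:comparable} and Corollary \ref{cr:neighbours}(ii), $\varphi$ is injective and
$$
d(\varphi(x),\varphi(z))\lesssim t^b\,d(\varphi(x),\varphi(y))\qquad\text{whenever }t=\frac{\norm{x-z}}{\norm{x-y}}\leq 2 .
$$
For $t>2$, repeated doubling along $[x,z]$ gives the same inequality with a larger absolute exponent. These inequalities imply that $\varphi$ and its inverse are continuous. Thus $\varphi$ is an $\omega$-quasisymmetric embedding for a fixed $\omega$.

Divide \eqref{eq:D} by $d(\varphi(x),\varphi(y))$ and use \eqref{eq:comparable}. Comparing norms shows that $\abs{D_e}/d(\varphi(x),\varphi(y))=1+O(\ep)$. So \eqref{eq:main} holds with a sign $s=s(x,y)$. Both molecules in \eqref{eq:main} depend continuously on $(x,y)$, so $s$ is locally constant when $\ep$ is small. The set of pairs of distinct points of $X$ is connected, and therefore $s$ is constant.

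Finally, let $H=d(\cdot,\varphi(X))$. By \eqref{eq:main}, $\abs{\duality{Tm_{xy},H}}\leq C\ep\lipnorm{H}$ for all $x\neq y$. By \eqref{eq:T}, this gives $\lipnorm{H}\leq(1+\ep)C\ep\lipnorm{H}$, and so $H=0$ for small $\ep$. Thus $\varphi(X)$ is dense in $N$. Being complete, it equals $N$.
\end{proof}

The map $\varphi$ need not be Lipschitz, however small $\ep$ is. The reason is that the factor by which it stretches distances can drift from scale to scale. The next example uses a weighted radial deformation, similar to constructions in \cite{AACD}.

\begin{example}
\label{ex:drift}
For $\abs{t}<1$, define $\varphi_t(x)=\norm{x}^tx$ and $A_t\delta(x)=\norm{x}^{-t}\delta(\varphi_t(x))$ for $x\neq 0$, with $\varphi_t(0)=0$. Suppose that $\norm{y}=\lambda\norm{x}$ with $0<\lambda\leq 1$. Since $|\lambda-\lambda^{1+t}|\leq\abs{t}(1-\lambda)$, both
$$
A_t(\delta(x)-\delta(y))-\norm{x}^{-t}\big(\delta(\varphi_t(x))-\delta(\varphi_t(y))\big)\quad\text{and}\quad\norm{x}^{-t}\big(\varphi_t(x)-\varphi_t(y)\big)-(x-y)
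$$
have norm at most $\abs{t}\norm{x-y}$. So $A_t$ extends to an operator on $\lipfree{X}$ of norm at most $1+2\abs{t}$, and it maps $m_{xy}$ to within $2\abs{t}$ of $m_{\varphi_t(x)\varphi_t(y)}$. For $0<t<1$ its inverse is $A_{-t/(1+t)}$, so its distortion is at most $(1+2t)^2$. Neither $\varphi_t$ nor its inverse is Lipschitz.
\end{example}

\section{Applications to non-linear geometry}
\label{sec:applications}

When the target is also a Banach space $Y$, the drift seen in Example \ref{ex:drift} can be cancelled. We use the barycentre map of \cite{GK}, which is the linear contraction $\operatorname{bar}:\lipfree{Y}\to Y$ determined by $\operatorname{bar}\delta(y)=y$.

\begin{theorem}
\label{th:main}
There are constants $\ep_0,C>0$ such that any two Banach spaces $X$ and $Y$ with $\dbm(\lipfree{X},\lipfree{Y})<1+\ep_0$ are Lipschitz isomorphic, and
$$
\dbm(\lipfree{X},\lipfree{Y})\leq d_L(X,Y)\leq 1+C\,\big(\dbm(\lipfree{X},\lipfree{Y})-1\big).
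$$
\end{theorem}

\begin{proof}
The first inequality is \eqref{eq:trivial}. The statement is trivial if both spaces have dimension at most $1$, so by symmetry we may assume that $\dim X\geq 2$. Let $\ep_0$ and $C$ be as in Theorem \ref{th:molecules}, with $\ep_0$ decreased so that $C\ep_0\leq\frac12$. Take any $\ep\leq\ep_0$ with $\dbm(\lipfree{X},\lipfree{Y})<1+\ep$, and choose a surjective $T:\lipfree{X}\to\lipfree{Y}$ that satisfies \eqref{eq:T}. Define
$$
u=\operatorname{bar}\circ T\circ\delta:X\to Y .
$$
Applying $\operatorname{bar}$ to \eqref{eq:main}, we get
\begin{equation}
\label{eq:u}
\norm{\frac{u(y)-u(x)}{\norm{y-x}}-s\,\frac{\varphi(y)-\varphi(x)}{\norm{\varphi(y)-\varphi(x)}}}\leq C\ep\qquad\text{for all }x\neq y .
\end{equation}
Hence $(1-C\ep)\norm{x-y}\leq\norm{u(x)-u(y)}\leq\norm{x-y}$. In particular, $u(X)$ is closed.

To see that $u$ is onto, let $w\in Y$ and $x\in X$, and suppose that $v=w-u(x)\neq 0$. The curve $t\mapsto\varphi^{-1}(\varphi(x)+stv)$, $t\geq 0$, is continuous, starts at $x$, and is unbounded. So it contains a point $y$ with $\norm{y-x}=\norm{v}$. By \eqref{eq:u},
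$$
\norm{u(y)-w}=\norm{u(y)-u(x)-v}\leq C\ep\norm{v}\leq\tfrac12\norm{u(x)-w}.
$$
It follows that $\dist(w,u(X))=0$, and so $w\in u(X)$. Thus $d_L(X,Y)\leq(1-C\ep)^{-1}\leq 1+2C\ep$. Now let $\ep$ decrease to $\dbm(\lipfree{X},\lipfree{Y})-1$.
\end{proof}

Whatever is known about the Lipschitz structure of $X$ can now be expressed in terms of $\lipfree{X}$.

\begin{corollary}
\label{cr:linear}
Let $X$ and $Y$ be Banach spaces with $\dbm(\lipfree{X},\lipfree{Y})=1+\ep<1+\ep_0$.
\begin{enumerate}[label={\upshape{(\alph*)}}]
\item If $X$ is finite-dimensional or a Hilbert space, then $\dbm(X,Y)\leq 1+C\ep$.
\item If $X$ is $c_0$, $\ell_p$ or $L_p[0,1]$ with $1<p<\infty$, then $Y$ is linearly isomorphic to $X$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) A bi-Lipschitz map from a finite-dimensional space into a finite-dimensional or Hilbert space has a point of differentiability. Its derivative there is a linear embedding with no larger distortion; see \cite[Chapters 6 and 7]{BL}. This settles the finite-dimensional case. If $X$ is a Hilbert space, it shows that every finite-dimensional subspace of $Y$ is within distance $1+C\ep$ of a Euclidean space. By taking an ultraproduct, $Y$ is within that distance of a Hilbert space. The latter has the same density character as $X$, so it is isometric to $X$ when $X$ is infinite-dimensional.

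(b) A Banach space that is Lipschitz isomorphic to one of these spaces is linearly isomorphic to it, by \cite{GKL} for $c_0$ and by \cite{HM} for the others.
\end{proof}

\begin{remark}
Theorem \ref{th:main} shows that $\dbm(\lipfree{X},\lipfree{Y})=1$ if and only if $d_L(X,Y)=1$. If $T$ is an exact isometry, then the proof applies to the same map $u$ for every small $\ep$. So $u$ is a surjective isometry, and it is linear by the Mazur--Ulam theorem. For general targets, Theorem \ref{th:molecules} says for instance that a complete metric space $N$ with $\dbm(\lipfree{\RR^n},\lipfree{N})<1+\ep_0$, $n\geq 2$, is quasisymmetrically homeomorphic to $\RR^n$. The threshold does not depend on $n$ or on the norm of $\RR^n$.
\end{remark}

Our argument gives no numerical value for $\ep_0$, because Propositions \ref{pr:nondegenerate} and \ref{pr:decay} are proved by contradiction. We end with two questions.

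\begin{question}
What is the largest $D$ such that $\dbm(\lipfree{X},\lipfree{Y})<D$ forces the Banach spaces $X$ and $Y$ to be Lipschitz isomorphic? By Theorem \ref{th:main} and \cite{DF}, we have $1<D<\infty$.
\end{question}

\begin{question}
Under the hypotheses of Theorem \ref{th:molecules}, must $N$ be bi-Lipschitz equivalent to $X$ even when it is not a Banach space?
\end{question}

\end{document}
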